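\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{claim}[equation]{Claim}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rems}[equation]{Remarks}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\LI}{\mathcal{LI}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\bb}{\mathbf{b}}

\begin{document}

\title[Length-intersection spectra]{Rigidity of the length-intersection spectrum for closed negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed negatively curved surface is determined by its marked length spectrum, but not by its unmarked one. For hyperbolic surfaces Mondal recovered rigidity without a marking by recording, along with the lengths of two simple closed geodesics, the angles at which they meet. We show that if all closed geodesics are allowed, then it is enough to count the angles, and the curvature need not be constant. The unmarked multiset of triples $(\ell(\gamma),\ell(\delta),\iota(\gamma,\delta))$ determines every closed orientable negatively curved surface up to isometry.
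\end{abstract}

\maketitle

\section*{Introduction}
Let $S$ be a closed connected orientable surface with a smooth metric of negative curvature. All surfaces in this paper are of this kind. Such metrics form an infinite dimensional family, and one would like to know which numerical data attached to the closed geodesics single out one of them when no labelling by homotopy classes is given.

\subsection*{Length spectrum rigidity}
With the labelling, the lengths suffice. This is the marked length spectrum theorem of Otal \cite{O} and Croke \cite{C}. Without it they do not. Vign\'eras \cite{V} found non-isometric hyperbolic surfaces with equal length spectra, and the method of Sunada \cite{Su} produces such pairs in variable curvature too. The positive results on the unmarked spectrum are generic or local. Wolpert \cite{W} proved that it determines a generic hyperbolic surface among hyperbolic surfaces. Humbert \cite{H} recently proved that it determines a hyperbolic metric among all nearby metrics; see also \cite{DDMO}.

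\subsection*{Angles and simple closed geodesics}
Another approach is to enlarge the spectrum and keep it unmarked. Mondal \cite{M} attached to each pair of simple closed geodesics their two lengths and the cyclically ordered list $\Theta(\gamma,\delta)$ of their intersection angles. He showed that this \emph{length-angle spectrum} determines every closed hyperbolic surface of given genus. The simple lengths alone determine a generic one \cite{BCK}.

Simple geodesics cannot give such a theorem in variable curvature. By Birman and Series \cite{BS}, a hyperbolic surface contains a disc that no simple closed geodesic enters. A small change of the metric in that disc leaves all their lengths and angles as they were.

\subsection*{Length-intersection spectrum}
We therefore use the set $\mathcal C(S)$ of all primitive unoriented closed geodesics. Of the list $\Theta(\gamma,\delta)$ we keep only the number of entries, which is the geometric intersection number $\iota(\gamma,\delta)$. The \emph{length-intersection spectrum} is the multiset
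\[
\LI(S)=\{(\ell(\gamma),\ell(\delta),\iota(\gamma,\delta)) : \gamma,\delta\in\mathcal C(S)\}.
\]
The convention for $\gamma=\delta$ plays no role.

\begin{thm*}
Let $S$ and $S'$ be closed orientable negatively curved surfaces. If $\LI(S)=\LI(S')$, then $S$ and $S'$ are isometric.
\end{thm*}

There is no assumption of genericity, analyticity, pinching or equal genus, and none on the multiplicities of lengths. In particular, intersection numbers tell apart every non-isometric pair of Vign\'eras or Sunada type.

\begin{rems}
$(i)$ By the examples above, the intersection numbers cannot be dropped, and the geodesics cannot both be required to be simple.

$(ii)$ It follows that the length-angle spectrum, taken over all closed geodesics and with multiplicities, determines every negatively curved surface. Since non-simple geodesics are used, this does not formally contain the theorem of \cite{M}. Nor does it answer the question on the simple length spectrum raised there.
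\end{rems}

The proof uses only certain growth rates. For $\delta\in\mathcal C(S)$ and $q>0$ put
\[
P_\delta(q)=\limsup_{T\to\infty}\frac1T\log\sum_{\ell(\gamma)\le T}e^{-q\,\iota(\gamma,\delta)},
\qquad E_S(L,q)=\max_{\ell(\delta)=L}P_\delta(q),
\]
with $\max\emptyset=-\infty$. The function $P_\delta$ is a version of the Manhattan curve of \cite{Bu}. A finite sum grows at the largest of the rates of its terms, so $\LI(S)$ determines $E_S$. Hence the Main Theorem follows from the next statement.

\begin{thm}\label{growth}
If $E_S=E_{S'}$, then $S$ and $S'$ are isometric.
\end{thm}

We now describe the argument. The basic obstacle is that exponentially many geodesics may share a length, as they do on arithmetic surfaces. A triple then says little about which geodesics produced it. We get around this by an extremal argument. Among the invariant measures that do not fill the surface, the largest entropy is attained on the complements of finitely many simple closed geodesics, which we call \emph{dominant}. For a long geodesic $\delta$, the rate $P_\delta(q)$ can come close to this entropy only if $\delta$ consists of boundedly many short pieces joined by long twists around a dominant geodesic. So $E_S$ recognizes the lengths of such curves.

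Each long twist contributes an exponentially small term to the length. Its coefficient records the positions of the adjacent pieces in coordinates that linearize the dominant geodesic. A priori one twist on $S$ could be imitated by several twists on $S'$ whose leading terms cancel. We rule this out by surrounding the pieces of interest with many pieces of the least possible cost in entropy. The outcome is a $C^1$ correspondence between the circles at infinity. A rescaling argument shows that it conjugates subgroups of finite index, and so the surfaces have a common finite cover. Finally the second order term of $P_\delta(q)$ in $q$ separates the different quotients of that cover.

Two ingredients have close precedents. Exponentially small terms along homoclinic orbits have been used for marked spectra in \cite{HKS,BDKL,GR}. For hyperbolic surfaces, Basmajian and Parlier \cite{BP} showed that the largest entropy of a proper subsurface is attained on the complement of a non-separating geodesic.

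\subsection*{Structure of the article}
In \S1 we collect standard facts. In \S2 we compute the effect of long twists. Dominant geodesics are the subject of \S3. The technical centre of the paper is \S4, where twisting patterns on $S$ are matched with patterns on $S'$. In \S5 we turn this matching into an isometry of universal covers, and \S6 completes the proof. The appendix contains two lemmas on arcs.

\section{Preliminaries}
We write $\tilde S$ for the universal cover, $\Gamma$ for the deck group and $\partial$ for the circle at infinity. Primes refer to a second surface. The notation $u\sim v$ means $u/v\to1$.

\subsection{The circle at infinity}
The weak stable and unstable foliations of the geodesic flow are $C^1$ \cite{HP}. This gives $\partial$ a $C^1$ structure that is invariant under isometries. Given horoballs at $x,y\in\partial$, let $d(x,y)$ be the signed distance between them. The Liouville form, suitably normalized, is a continuous, nowhere vanishing, symmetric form $\omega=\rho(x,y)\,dx\,dy$ on the complement of the diagonal in $\partial\times\partial$. It satisfies
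\begin{equation}\label{cross}
d(x,y)+d(x',y')-d(x,y')-d(x',y)=\int_{x'}^{x}\!\int_{y'}^{y}\omega
\end{equation}
when the two arcs of integration are disjoint \cite{O,O2}. These \emph{cross ratios} determine the translation lengths of deck transformations. We use the theorem of Otal and Croke in the following form: a homeomorphism $\partial\to\partial'$ that conjugates the deck groups of two closed surfaces and preserves translation lengths is induced by an isometry.

Fix $p\in\partial$. The primitives of the non-zero multiples of $\rho(p,y)\,dy$ are called \emph{affine coordinates with viewpoint $p$}. They map $\partial\setminus\{p\}$ onto $\R$. Indeed, by compactness of $T^1S$, on a piece of unit length of a horocycle centred at $p$ such a coordinate is uniformly comparable to a multiple of arclength. On the other hand, a fixed compact arc of $\partial\setminus\{p\}$ is the shadow of arbitrarily short horocyclic arcs.

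The inverse $\sigma$ of an affine coordinate, with $\sigma(\infty)=p$, is an \emph{affine parametrization}. It is determined by the triple $(\sigma(\infty),\sigma(0),\sigma(1))$. It depends continuously on this triple, both uniformly and in the $C^1$ sense on compact subsets of $\R$. Hence $\Gamma$ acts cocompactly on the space of affine parametrizations.

\subsection{Invariant measures}
By a \emph{measure} we mean a probability measure $\mu$ on $T^1S$ that is invariant under the geodesic flow. Its entropy $h(\mu)$ is upper semicontinuous. For a geodesic or geodesic segment $z$, let $\iota(\mu,z)$ be the $\mu$-average number of transverse crossings with $z$ per unit time. On open segments this is lower semicontinuous in the pair $(\mu,z)$. We say that $z$ \emph{crosses} $\mu$ if $\iota(\mu,z)>0$, and that $\mu$ is \emph{non-filling} if some complete geodesic does not cross it. The non-filling measures form a compact set.

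For $\delta\in\mathcal C(S)$ the function $\mu\mapsto\iota(\mu,\delta)$ is affine and continuous \cite{Bo}. So it is a uniform limit of integrals of H\"older functions. The periodic orbit formula for pressure \cite{PP} then gives
\begin{equation}\label{var}
P_\delta(q)=\max\Big\{0,\ \max_\mu\big(h(\mu)-q\,\iota(\mu,\delta)\big)\Big\}.
\end{equation}

\subsection{The complement of a simple closed geodesic}\label{complement}
The complete geodesics in a connected subsurface with geodesic boundary form a basic set for the geodesic flow of the corresponding cover. This set has a unique measure of maximal entropy, which has full support. So its proper closed invariant subsets have smaller entropy \cite{BR,PP}.

Let $a$ be a non-separating simple closed geodesic and $\LL$ the family of its lifts. The closures of the components of $\tilde S\setminus\bigcup\LL$ are called \emph{regions}. Let $\Omega_a$ be the basic set of $S$ cut along $a$, and let $\mu_a$ be its measure of maximal entropy, viewed also on $T^1S$. Every geodesic other than $a$ crosses $\mu_a$, since a lift of it enters the interior of a region and so has limit points of that region on both sides.

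An \emph{arc} is an unordered pair $e$ of lifts that bound a common region. We identify it with their common perpendicular. No geodesic of the region is tangent to $e$, so crossings with the projection of $e$ are counted by a H\"older function $\varphi_e$ on $\Omega_a$. For a finite real combination $z$ of arcs we define $\varphi_z$ linearly and call $\kappa(z)=\int\varphi_z\,d\mu_a$ the \emph{cost} of $z$. The pressure on $\Omega_a$ is analytic in $q$, and
\begin{equation}\label{taylor}
\operatorname{Pr}(-q\varphi_z)=h(\mu_a)-q\,\kappa(z)+\tfrac12q^2Q(z)+O(q^3).
\end{equation}
Here the variance $Q$ is a quadratic form, and $Q(z)=0$ if and only if $\varphi_z$ is cohomologous to a constant \cite{PP}.

\section{Twists: lengths and linear coordinates}
We fix $a$ as in \S\ref{complement}, with a base point on it, and study the geodesics that are asymptotic to $a$ at both ends.

\subsection{Frames and letters}
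A \emph{frame} $f$ is an oriented lift of $a$, parametrized so that $f(0)$ lies over the base point, together with two affine coordinates $s_f$ and $t_f$. Writing $f^\pm$ for the ends of the lift, we require that $s_f$ has viewpoint $f^-$ and vanishes at $f^+$, and that $t_f$ has viewpoint $f^+$ and vanishes at $f^-$. We normalize them so that $\omega=dt_f\,ds_f$ at $(f^-,f^+)$. The same equality then holds at all points $(f^-,y)$ and $(x,f^+)$. The remaining freedom is $(s_f,t_f)\mapsto(cs_f,t_f/c)$ with $c\ne0$.

Let $A_f\in\Gamma$ be the translation by $\ell(a)$ along $f$. It multiplies $s_f$ by $\Lambda^{-1}$ and $t_f$ by $\Lambda$, where $\Lambda=\Lambda(a)>1$.

A \emph{letter} is a pair $b=(f,g)$ of frames on different lifts. It stands for the geodesic from $f^-$ to $g^+$. Put
\[
s(b)=s_f(g^+),\qquad t(b)=t_g(f^-),\qquad J(b)=\frac{ds_g}{ds_f}(g^+)=\frac{dt_f}{dt_g}(f^-),
\]
\[
D(b)=s(b)\,t(b)\,J(b),\qquad \tau(b)=\lim_{T\to\infty}\big(d(f(-T),g(T))-2T\big).
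\]
The numbers $s,t,J,D$ are non-zero. The number $D(b)$, and $\tau(b)$ modulo $\ell(a)$, depend only on the two oriented lifts. Reversing the letter exchanges $s$ and $t$ and preserves $J$, $D$ and $\tau$.

Let $X\subset\partial$ be the dense set of ends of lifts. Each $y\in X$ is $g^+$ for a unique oriented lift $g$. For $p\neq y$ define a covector at $y$ by
\[
\theta_p(y)=t_g(p)\,ds_g=\Big(\int_{g^-}^{p}\rho(x,y)\,dx\Big)dy ,
\]
where the arc of integration avoids $y$. Then $D(f,g)=s_f(g^+)\cdot(\theta_{f^-}(g^+)/ds_f)$.

\begin{lem}\label{proper}
If $y_n\in X$ are distinct, $y_n\to y$ and $p_n\to p\ne y$, then $|\theta_{p_n}(y_n)|\to\infty$. Up to $\Gamma$ and the choice of frames, only finitely many letters have $|D|$ below a given bound.
\end{lem}
\begin{proof}
Write $y_n=g_n^+$. Since $\LL$ is locally finite, $g_n^-\to y$. The integral of $\rho(\cdot,y)$ diverges on both sides of $y$, which gives the first statement. For the second, fix $f$ and apply a power of $A_f$ so that $1\le|s_f(g^+)|\le\Lambda$.
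\end{proof}

\subsection{Words}
A \emph{word} $w$ with $|w|=r$ letters is a sequence of frames $f_0,\dots,f_r$ such that each $b_i=(f_{i-1},f_i)$ is a letter. The inner frames are its \emph{junctions}. To the $i$-th junction we attach the number
\[
x_i=x(b_i,b_{i+1})=t(b_i)\,s(b_{i+1}),
\]
which depends only on the three oriented lifts. Given $n=(n_1,\dots,n_{r-1})$, apply $A_{f_i}^{n_i}$ to all the frames after $f_i$, for each $i$, and keep only the first and last frames. For large $n_i$ this gives a letter $w(n)$, the \emph{twisted word}.

\begin{lem}\label{twist}
Let $r\geq2$, let all $n_i\to\infty$, and put $y_i=\Lambda^{-n_i}x_i$. Then
\[
\frac{s(w(n))}{s(b_1)}-1\sim\frac{y_1}{D(b_1)},\qquad
\frac{t(w(n))}{t(b_r)}-1\sim\frac{y_{r-1}}{D(b_r)},\qquad
D(w(n))\sim\frac{\prod D(b_i)}{\prod y_i}.
\]
Moreover $\tau(w(n))-\ell(a)\sum n_i-\sum\tau(b_i)$ tends to $0$. For $r=2$ it is $\sim y_1$.
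\end{lem}
\begin{proof}
Read in the frame of the $i$-th junction, the final end of $w(n)$ has $s$-coordinate $\Lambda^{-n_i}(s(b_{i+1})+o(1))$. Near $f_1^+$ the coordinate $s_{f_0}$ is a $C^1$ function of $s_{f_1}$, with derivative $1/J(b_1)$ at $0$. This gives the first formula, and the second follows by reversal. The chain rule gives $J(w(n))\sim\Lambda^{\sum n_i}\prod J(b_i)$, and hence the third.

For $r=2$ the last expression is a cross ratio. By \eqref{cross} it is the integral of $\omega$ over the box $[0,t(b_1)]\times[0,\Lambda^{-n_1}s(b_2)]$ in the coordinates $(t_{f_1},s_{f_1})$. The density of $\omega$ tends to $1$ uniformly on this box, so the integral is $\sim y_1$. For general $r$ we get a sum of $r-1$ such integrals, each tending to $0$.
\end{proof}

A \emph{configuration} $\cc$ is a finite non-empty list of letters, each taken up to $\Gamma$, reversal and the choice of frames. Put $\tau(\cc)=\sum_{b\in\cc}\tau(b)\in\R/\ell(a)\Z$. We regard a word also as the configuration of its letters.

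A sequence of letters \emph{degenerates} to a word $v$ if it has the form $v(m)$, up to $\Gamma$, with all $m_i\to\infty$. A constant sequence degenerates to itself. A sequence of configurations degenerates if each entry does, and its limit is the list of all the letters so obtained. A sequence of closed geodesics $\delta_n$ degenerates to $\cc$ if they follow the letters of $\cc$ cyclically, with twists of length tending to $\infty$ in between. In that case
\begin{equation}\label{closed}
\ell(\delta_n)\equiv\tau(\cc)+o(1)\pmod{\ell(a)}.
\end{equation}
For a letter $b=(f,\gamma f)$ with $\gamma\in\Gamma$, the closed geodesic of $\gamma A_f^N$ has length $N\ell(a)+\tau(b)+o(1)$. It is primitive for large $N$.

\begin{defn}
Two words, possibly on different surfaces, \emph{match} if they have the same numbers $D(b_i)$ and the same numbers $x_i$.
\end{defn}

It suffices that the numbers $x_i$ agree up to powers of the multiplier $\Lambda'$ of the second word, since such powers can be absorbed by twisting. A letter and the adjacent number $x_i$ determine one end of the next lift, and hence that oriented lift. The same holds for the previous lift. Therefore:
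\begin{equation}\label{unique}
\text{\emph{two matching words with a common $i$-th letter coincide.}}
\end{equation}
Here we compare words as sequences of oriented lifts.

\section{Entropy and dominant geodesics}
From now on $S$ and $S'$ satisfy $E_S=E_{S'}$. Let $h_*>0$ be the largest entropy of a non-filling measure on either surface. It is attained, by compactness and upper semicontinuity.

\subsection{Dominant geodesics}
A non-separating simple closed geodesic $a$ on $S$ or $S'$ is \emph{dominant} if $h(\mu_a)=h_*$. For each such $a$ fix an open neighbourhood $U_a$ of its unit tangent vectors. We take it so small that a geodesic segment staying in $U_a$ follows a single oriented lift of $a$.

\begin{lem}\label{dominant}
The non-filling measures of entropy $h_*$ are the measures $\mu_a$ with $a$ dominant, and there are finitely many. There are $\eta\in(0,h_*)$, $C>0$ and open neighbourhoods $\NN_a$ of $\mu_a$ with the following properties.

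$(a)$ If $\mu\in\NN_a$, then the part of any geodesic $z$ outside $U_a$ is covered by at most $C\iota(\mu,z)$ segments of length $C$.

$(b)$ A non-filling measure of entropy greater than $h_*-\eta$ lies in some $\NN_a$, and $a$ is the only geodesic that does not cross it.
\end{lem}
\begin{proof}
Let $\mu$ be ergodic and non-filling, with positive entropy. We first find a simple closed geodesic that does not cross $\mu$; compare \cite{BIPP}. Let $Z$ be the closed set of geodesics in $\tilde S$ that do not cross $\mu$, and take $z\in Z$. If $z$ crosses another member of $Z$, consider its class under the equivalence relation on $Z$ generated by crossing. This class lies on one side of any geodesic in the support of $\mu$, so its convex hull has a boundary geodesic. A geodesic that crosses this boundary must cross a member of the class. So the boundary geodesic lies in $Z$ and crosses no member of $Z$. In either case $Z$ contains the lift of a simple geodesic, and hence that of a minimal lamination.

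If this lamination is not a closed geodesic, it fills a subsurface. Apart from its leaves, no recurrent geodesic enters the interior of that subsurface without crossing it \cite{CEM}. Laminations carry no entropy \cite{BS}. So the subsurface has a boundary, and the boundary does not cross $\mu$.

Thus $\mu$ lives on a component of the complement of a simple closed geodesic $a$. Suppose that $h(\mu)=h_*$. If $a$ were separating, this component would be properly contained in the complement of a non-separating geodesic, which would have larger entropy. So $a$ is non-separating and $\mu=\mu_a$. Every geodesic other than $a$ crosses $\mu_a$, so a non-filling measure of entropy $h_*$ has only one ergodic component.

By compactness and lower semicontinuity there are $R,c>0$ and $\NN_a$ such that $\iota(\mu,\sigma)\ge c$ whenever $\mu\in\NN_a$ and $\sigma$ is a segment of length $R$ centred at a vector outside $U_a$. A maximal disjoint family of such segments in $z$ gives $(a)$. In particular only $a$ can fail to cross a measure in $\NN_a$. So the maximizers are isolated, and hence finite in number. Upper semicontinuity of entropy gives $(b)$.
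\end{proof}

We fix a non-principal ultrafilter $\UU$ on $\mathbb N$ along which
\begin{equation}\label{bohr}
n\ell(a)\to0 \pmod{\ell(a')},\qquad n\log\Lambda(a)\to0\pmod{\log\Lambda(a')}
\end{equation}
for all dominant $a,a'$. It exists because rotations of a torus are recurrent. In \S3 and \S4 all limits are taken along $\UU$. In particular a sequence with finitely many values counts as constant.

\subsection{The pressure of a configuration}
Let $\cc$ be a configuration for a dominant geodesic $a$. Let $\iota(\mu,\cc)$ be the sum of $\iota(\mu,\cdot)$ over the geodesics of its letters, and put
\[
\Pi_\cc(q)=\max\{h(\mu)-q\,\iota(\mu,\cc): a\text{ does not cross }\mu\}.
\]
We only consider $q$ for which this is positive. The maximum is then attained at an ergodic measure with no atom on $a$. For such a measure, almost every geodesic crosses the letter $(f,g)$ exactly when it separates the two lifts. This has three consequences.

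First, the lifts that separate $f$ from $g$ divide the letter into arcs, and $\Pi_\cc(q)$ is the pressure \eqref{taylor} for the sum of all the arcs of $\cc$. We write $\kappa(\cc)$ and $Q(\cc)$ for the cost and variance of this sum. Second, these quantities do not depend on the orientations of the frames. Third, a geodesic that separates the two ends of a chain of lifts separates two consecutive ones. Together with \eqref{var} this gives
\begin{equation}\label{mono}
\kappa(w(n))\le\kappa(w),\qquad \Pi_{w(n)}(q)\ge\Pi_w(q),\qquad P_{\delta}(q)\ge\Pi_{(f,\gamma f)}(q),
\end{equation}
where $\delta$ is the closed geodesic of $\gamma A_f^N$ and $N$ is large.

\begin{lem}\label{compact}
Let $q>0$ and $\beta>h_*-\eta$. All configurations below belong to dominant geodesics.

$(1)$ If $\Pi_{\cc_n}(q)\ge\beta$, then $\cc_n$ degenerates to some $\cc$ with $\Pi_\cc(q)\ge\beta$.

$(2)$ If $\ell(\delta_n)\to\infty$ and $P_{\delta_n}(q)\ge\beta$, then $\delta_n$ degenerates to some $\cc$ with $\Pi_\cc(q)\ge\beta$.

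$(3)$ Given $\bb$, if $q$ is small enough, then $\Pi_\cc(q)\ge\Pi_\bb(q)$ implies $\kappa(\cc)\le\kappa(\bb)$.

$(4)$ The costs of letters have a positive minimum $\kappa_0$, which is attained by finitely many letters up to $\Gamma$, $\Gamma'$ and the choice of frames.
\end{lem}
\begin{proof}
Suppose that $\mu_n\in\NN_a$, that $\mu_n\to\mu$, and that $\iota(\mu_n,\cc_n)$ is bounded. Every letter leaves $U_a$. By Lemma \ref{dominant}$(a)$ there are boundedly many letters, and each consists of boundedly many bounded segments and segments that follow a lift of $a$. Keep the lifts that are followed for a time tending to $\infty$. Consecutive ones are a bounded distance apart, so they form finitely many pairs up to deck transformations. Hence $\cc_n$ degenerates to a configuration $\cc$, and lower semicontinuity gives
\begin{equation}\label{lsc}
\iota(\mu,\cc)\le\lim\iota(\mu_n,\cc_n).
\end{equation}
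The same holds for closed geodesics whose lengths tend to $\infty$.

For $(1)$, take measures $\mu_n$ that attain $\Pi_{\cc_n}(q)$. They lie in $\NN_a$ by Lemma \ref{dominant}$(b)$, and $\iota(\mu_n,\cc_n)\le h_*/q$. Now use \eqref{lsc} and the upper semicontinuity of entropy.

For $(2)$, take $\mu_n$ attaining \eqref{var}, with limit $\mu$. The numbers $\iota(\mu_n,\delta_n)$ are bounded. So $\delta_n$ contains segments whose lengths tend to $\infty$ and whose intersection with $\mu_n$ tends to $0$. Their limit does not cross $\mu$. As $h(\mu)\ge\beta$, there is a dominant $a$ that does not cross $\mu$ and has $\mu\in\NN_a$. We conclude as in $(1)$.

For $(3)$, suppose that $q_n\to0$ and $\Pi_{\cc_n}(q_n)\ge\Pi_\bb(q_n)\ge h_*-q_n\kappa(\bb)$. The maximizing measures then satisfy $h(\mu_n)\to h_*$ and $\iota(\mu_n,\cc_n)\le\kappa(\bb)$. So they converge to some $\mu_a$, and $\cc_n$ degenerates to some $\cc$. By \eqref{mono} and \eqref{lsc}, $\kappa(\cc_n)\le\kappa(\cc)\le\kappa(\bb)$ for almost all $n$. So there is no sequence of counterexamples.

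For $(4)$, the infimum $\kappa_0$ is positive by Lemma \ref{dominant}$(a)$. A sequence of distinct letters with costs tending to $\kappa_0$ would degenerate to at least two letters of total cost at most $\kappa_0$, which is impossible.
\end{proof}

Letters of cost $\kappa_0$ are called \emph{cheap}. Each consists of a single arc. If $a$ has a cheap letter, then every lift of $a$ belongs to one, with arbitrary orientations.

\section{Matching of words}
Let $a$ be a dominant geodesic, on either surface, that has a cheap letter. Let $w$ be a word for $a$ and let $K>\kappa(w)/\kappa_0$ be an integer. Add $2K$ cheap letters at each end of $w$, orienting the last frame so that it projects to the same oriented geodesic as the first. We call the resulting word $W$ a \emph{padding} of $w$. For $1\le i\le K$, let $W_i$ be $W$ with $2i-1$ letters deleted at each end. It contains $w$.

\begin{thm}\label{matching}
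For every small enough $q>0$ there are a dominant geodesic $a'$ on the other surface and a configuration $\cc$ for $a'$ such that:

$(1)$ $\Pi_\cc(q)\ge\Pi_W(q)$ and $\kappa(\cc)\le\kappa(W)$;

$(2)$ $\cc$ has at least $|W|$ letters;

$(3)$ for some $i$, the list $\cc$ contains the letters of a word that matches $W_i$. If $\cc$ has exactly $|W|$ letters, this holds with $i=1$.
\end{thm}

\begin{proof}
Take $q$ so small that $\Pi_W(q)>h_*-\eta$ and that Lemma \ref{compact}$(3)$ applies to $W$.

\smallskip
\emph{Step 1: construction of $\cc$.}
Number the $k=|W|-1$ junctions of $W$ as follows. The $i$-th \emph{layer} consists of the junctions on the inner side of the $(2i-1)$-st and $2i$-th letters from either end. Give these four junctions the numbers $4i-3,\dots,4i$ from left to right. Give the junctions of $w$ the remaining numbers in any order.

Let $\bb_j$ be the list of letters obtained by cutting $W$ at the junctions $1,\dots,j$ and twisting $n_l$ times at the junction $l$ for each $l>j$. Put
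\[
T_j=\sum_{b\in\bb_j}\tau(b)-\ell(a)(n_{j+1}+\dots+n_k)\in\R .
\]
We let $n_1\to\infty$ with the other exponents fixed, then $n_2\to\infty$, and so on. The $j$-th limit is called \emph{level $j$}. Statements about exponents are meant for almost all of them, with respect to this iterated ultrafilter.

We construct configurations $\cc_j=\cc_j(n_{j+1},\dots,n_k)$ for a dominant geodesic $a'$ on the other surface such that
\begin{equation}\label{induct}
\Pi_{\cc_j}(q)\ge\Pi_W(q),\qquad \tau(\cc_j)\equiv T_j\pmod{\ell(a')}.
\end{equation}
The single letter of $\bb_0$ closes up to geodesics $\delta_N$ of length $N\ell(a)+T_0+o(1)$, and $P_{\delta_N}(q)\ge\Pi_W(q)$ by \eqref{mono}. Since $E_S=E_{S'}$, the other surface has geodesics of the same lengths that satisfy the same inequality. By Lemma \ref{compact}$(2)$ they degenerate to a configuration $\cc_0$. It satisfies \eqref{induct} by \eqref{closed} and \eqref{bohr}. There are finitely many dominant geodesics, so we may take $a'$ independent of the exponents.

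Given $\cc_{j-1}$, let $\cc_j$ be its limit at level $j$, which exists by Lemma \ref{compact}$(1)$. Then \eqref{induct} persists by Lemma \ref{twist}. Put $\cc=\cc_k$. Part $(1)$ follows from Lemma \ref{compact}$(3)$.

\smallskip
\emph{Step 2: most levels create one junction.}
Let $e_j$ be the increase in the number of letters from $\cc_{j-1}$ to $\cc_j$. It is bounded, so we may take it to be constant. At level $j$, one letter of $\bb_{j-1}$ degenerates to two letters $(Y,Z)$. By Lemma \ref{twist},
\[
T_{j-1}-T_j\sim y:=\Lambda^{-n_j}x(Y,Z).
\]
This difference tends to $0$ and is not $0$. So $\cc_{j-1}$ is not constant at level $j$, that is, $e_j\ge1$. This proves $(2)$.

Each letter of $\cc$ costs at least $\kappa_0$, and $\kappa(\cc)\le4K\kappa_0+\kappa(w)$. Hence
\[
\sum_j(e_j-1)\le\kappa(w)/\kappa_0-|w|<K .
\]
So there is a layer $i$ in which all four levels have $e_j=1$. If $\cc$ has exactly $|W|$ letters, every layer has this property.

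Write $u\simeq v$ if $u/v$ is a power of $\Lambda'=\Lambda(a')$. Suppose that $e_j=1$. Then exactly one letter of $\cc_{j-1}$ varies at level $j$. It is a two-letter word $(Y',Z')$ twisted $m\to\infty$ times. Put $y'=\Lambda'^{-m}x(Y',Z')$. Two real numbers that tend to $0$ and agree modulo $\ell(a')$ are eventually equal. So \eqref{induct}, Lemma \ref{twist} and \eqref{bohr} give
\begin{equation}\label{single}
y'\sim y,\qquad x(Y,Z)\simeq x(Y',Z').
\end{equation}

\smallskip
\emph{Step 3: two consecutive levels.}
Suppose that $e_j=e_{j+1}=1$. Keep the notation of \eqref{single} for level $j$, and suppose that at level $j+1$ the letter $Z$ degenerates to $(M,Z_1)$. Let $y_1\sim y_1'$ be the small quantities of \eqref{single} at level $j+1$. By Lemma \ref{twist},
\[
x(Y,Z)=x(Y,M)\Big(1+\frac{y_1}{D(M)}(1+o(1))\Big).
\]
This converges and is not constant, even modulo powers of $\Lambda'$. So one of $Y',Z'$ is the letter that varies at level $j+1$, and the other is constant. Reversing the word $(Y',Z')$ if necessary, we may assume that $Z'$ degenerates to $(M',Z_1')$. Then
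\[
x(Y',Z')=x(Y',M')\Big(1+\frac{y_1'}{D(M')}(1+o(1))\Big).
\]
The quotient $x(Y,Z)/x(Y',Z')$ is a power of $\Lambda'$ and converges, so it is constant. Comparing the two expansions, we obtain
\begin{equation}\label{pair}
D(M')=D(M),\qquad x(Y,M)\simeq x(Y',M'),\qquad x(M,Z_1)\simeq x(M',Z_1').
\end{equation}
By Lemma \ref{proper}, $M'$ is constant at every later level at which $M$ is.

Now consider the layer $i$ found in Step 2. Its four levels cut a twisted word $(p_1,p_2,V,p_3,p_4)$ from left to right. The $p_l$ are cheap letters, and $V$ depends only on later exponents. Apply \eqref{pair} three times, with $M=p_2$, $M=V$ and $M=p_3$. In the second and third applications $Y'$ is the preceding $M'$, which is constant, so no further reversal is needed. We obtain three entries of $\cc_{4i}$ that form a word $(p_2',V',p_3')$ matching $(p_2,V,p_3)$.

\smallskip
\emph{Step 4: the remaining levels.}
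We show that the matching survives each later level, whatever the value of $e_j$. At such a level an inner letter $Z$ of the first word degenerates to $(Z_1,Z_2)$, with small quantity $y$. The other letters are constant, and by Lemma \ref{proper} so are the letters matched with them. The letter $Z'$ matched with $Z$ degenerates to a word $(Z_1',\dots,Z'_{r+1})$, with small quantities $y_1',\dots,y_r'$. Here $r\ge1$, because $|D(Z')|=|D(Z)|\to\infty$.

We have two equalities for the junctions at the ends of $Z$, and the equality $D(Z)=D(Z')$. Expanding them by Lemma \ref{twist}, as in Step 3, gives
\[
\frac{y}{D(Z_1)}\sim\frac{y_1'}{D(Z_1')},\qquad
\frac{y}{D(Z_2)}\sim\frac{y_r'}{D(Z_{r+1}')},\qquad
\frac{D(Z_1)D(Z_2)}{y}\sim\frac{\prod D(Z'_l)}{\prod y'_l}.
\]
So $y_1'$ and $\prod y_l'$ are both comparable to $y$, which forces $r=1$. Let $\lambda=\lim y_1'/y$. The first two relations give $D(Z_l')=\lambda D(Z_l)$ for $l=1,2$. The third then gives $\lambda=1$. By \eqref{bohr}, $x(Z_1,Z_2)\simeq x(Z_1',Z_2')$, and the equalities at the two ends pass to the limit. So the two longer words match. After level $k$ we have a word matching $W_i$, which proves $(3)$.
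\end{proof}

\section{From matching words to isometries}
Exchanging the surfaces if necessary, we fix a dominant geodesic $a$ on $S$ that has a cheap letter. By Theorem \ref{matching}, every word for $a$ is matched by a word for a dominant geodesic on $S'$. In the next statement and its proof, primes may refer to either of the two surfaces.

\begin{thm}\label{isometry}
There is a word $u$ for $a$ with the following property. If a word $u'$ for a dominant geodesic $a'$ matches $u$, then there is an isometry $F$ of the universal covers with $F(\LL)=\LL'$ and $F(u)=u'$.
\end{thm}

\subsection{A map of circles}
For a word $u$, count the words that match it, over all dominant geodesics and up to deck transformations. The number is finite by Lemma \ref{proper} and \eqref{unique}. Choose $u$ so that it is least. For any extension of $u$, restriction maps the words matching the extension injectively to the words matching $u$. By minimality this map is onto. So every $u'$ that matches $u$ extends to match every extension of $u$.

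Let $g,g'$ be the last frames of $u,u'$. Scale $g'$ so that the last letters have the same value of $t$. Define $H_0=s_{g'}^{-1}\circ s_g$, with $H_0(g^-)=g'^-$. Extend $u$ by an arbitrary frame $k$, and let $k'$ give the matching extension of $u'$. Equality of the numbers $x$ says that $H_0(k^+)=k'^+$. Equality of the numbers $D$ then says that $H_0$ pulls back $\theta'_{g'^-}(k'^+)$ to $\theta_{g^-}(k^+)$. Both covectors vanish in the remaining case of the point $g^+$. So $(H_0,g^-)$ is exact in the following sense.

\begin{defn}
A pair $(H,p)$ is \emph{affine} if $H=\sigma'\circ\sigma^{-1}$ for affine parametrizations $\sigma,\sigma'$ with $\sigma(\infty)=p$. We call $p$ its viewpoint. The pair is \emph{exact} if in addition $H(y)\in X'$ and $H^*\theta'_{H(p)}(H(y))=\theta_p(y)$ for all $y\in X\setminus\{p\}$.
\end{defn}

The group $\Gamma'\times\Gamma$ acts on exact pairs by composition. Suppose that exact pairs $(H_n,p_n)$ converge to an affine pair $(H,p)$, and let $y\in X\setminus\{p\}$. The covectors $\theta'_{H_n(p_n)}(H_n(y))$ are bounded, so Lemma \ref{proper} gives
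\begin{equation}\label{discrete}
H_n(y)=H(y)\quad\text{for all large }n.
\end{equation}
In particular $(H,p)$ is exact. The next lemma makes \eqref{discrete} locally uniform in $y$.

\begin{lem}\label{zoom}
Let $(H_n,p_n)\to(H,p)$ and $(K_n,r_n)\to(K,r)$ be convergent sequences of exact pairs. Let $z_n\to z\notin\{p,r\}$, and suppose that $H$ and $K$ have the same value and derivative at $z$. Then $H_n(z_n)=K_n(z_n)$ for all large $n$.
\end{lem}
\begin{proof}
Suppose not, and pass to a subsequence on which equality fails. Near $z$, the maps $G_n=H_n^{-1}K_n$ converge in $C^1$ to a map that fixes $z$ with derivative $1$. Fix $\varepsilon\in(0,1)$. Let $\sigma_n$ be the affine parametrization with viewpoint $p_n$ such that $\sigma_n(0)=z_n$ and $\sigma_n(\varepsilon)=G_n(z_n)$. It shrinks compact subsets of $\R$ to $z$. So $\sigma_n^{-1}G_n\sigma_n$ converges locally uniformly to the translation by $\varepsilon$. Also $\sigma_n^{-1}(r_n)\to\infty$.

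Choose $\gamma_n\in\Gamma$ and $\gamma_n'\in\Gamma'$ so that $\gamma_n\sigma_n$ and $\gamma_n'H_n\sigma_n$ lie in fixed compact sets of affine parametrizations, independent of $\varepsilon$. Pass to limits $\sigma,\sigma'$. Then
\[
\gamma_n'H_n\gamma_n^{-1}\to\sigma'\circ\sigma^{-1},\qquad
\gamma_n'K_n\gamma_n^{-1}\to\sigma'\circ(\sigma^{-1}+\varepsilon),
\]
and in both cases the viewpoints converge to $\sigma(\infty)$. So both limits are exact. They differ at every point other than $\sigma(\infty)$. As $\varepsilon\to0$ along a suitable sequence, they converge to one and the same affine pair. This contradicts \eqref{discrete}.
\end{proof}

\subsection{Proof of Theorem \ref{isometry}}
Fix disjoint closed intervals $I,I^-\subset\partial$. Call an exact pair \emph{normalized} if its viewpoint lies in $I^-$ and it maps the triple formed by the viewpoint and the ends of $I$ into a fixed compact set of triples. We take this set to meet every $\Gamma'$-orbit. The normalized pairs form a compact set. We use two consequences of Lemma \ref{zoom}.

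\smallskip
$(i)$ \emph{Normalized pairs have only finitely many restrictions to $I$.} Otherwise there is a convergent sequence with pairwise distinct restrictions. Apply the lemma to its consecutive terms, at points where they differ.

$(ii)$ \emph{Two normalized pairs that agree on $I$ agree on the closure of the component containing $I$ of the complement of their viewpoints.} At an end of a maximal interval of agreement that is not a viewpoint, the two maps have the same value and derivative. The lemma, applied to constant sequences, shows that they agree near that point.
\smallskip

Consider the normalized pairs $(\gamma'H_0\gamma,\gamma^{-1}g^-)$. Their viewpoints are dense in $I^-$. By $(i)$, there is a class of them with a common restriction to $I$ whose viewpoints are dense in an interval $I_0\subset I^-$. Let $H_1,H_2$ belong to this class and have viewpoints $p_1,p_2\in I_0$. By $(ii)$ they agree outside the interval $(p_1,p_2)\subset I_0$. If $H_3$ belongs to the class and has its viewpoint $p_3$ in that interval, then $(ii)$ gives $H_1(p_3)=H_3(p_3)=H_2(p_3)$. These points $p_3$ are dense in the interval, so $H_1=H_2$ on all of $\partial$.

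It follows that the group
\[
\Gamma_1=\{\gamma\in\Gamma: H_1\gamma\in\Gamma'H_1\}
\]
has an orbit that is dense in $I_0$. Its limit set then has interior, so it is all of $\partial$, and $\Gamma_1$ acts minimally. The set of $p$ for which $(H_1,p)$ is exact is non-empty, closed and $\Gamma_1$-invariant. Hence every map in $\Gamma'H_0\Gamma$ is exact for every viewpoint.

Now fix one viewpoint in $I^-$. By $(i)$ and $(ii)$, the set $\Gamma'H_0\Gamma$ is a finite union of $\Gamma'$-cosets. So $H_0$ conjugates a subgroup $\Gamma_0$ of finite index in $\Gamma$ into $\Gamma'$. The image is a closed surface group, so it has finite index too.

Since $H_0$ is affine for every viewpoint, it is a $C^1$ diffeomorphism, and $H_0^*\omega'/\omega$ is a function of the first variable alone. By symmetry this function is constant. For an oriented lift $k$, the covector $\theta_p(k^+)$ vanishes only at $p=k^-$. So exactness shows that $H_0$ maps the two ends of a lift of $a$ to the two ends of a lift of $a'$, and then that the constant is $1$. Hence $H_0$ preserves cross ratios and translation lengths. By the theorem of Otal and Croke it is induced by an isometry $F$, and $F(\LL)\subset\LL'$.

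If this inclusion were strict, the image of some region of $\LL$ would properly contain a region of $\LL'$. Modulo $\Gamma_0$, this would give a basic set with a proper closed invariant subset of the same entropy $h_*$, which is impossible. So $F(\LL)=\LL'$.

Finally, $F$ carries $s_g$ to $s_{g'}$, and hence $t_g$ to $t_{g'}$. By our choice of scale it maps the last letter of $u$ to the last letter of $u'$. So $F(u)=u'$ by \eqref{unique}. \qed

\section{Proof of the Main Theorem}
We now know that $S$ and $S'$ have a common finite cover. To finish the proof of Theorem \ref{growth} we compare their deck groups inside the group $\Delta$ of all isometries of $\tilde S$ that preserve $\LL$. An element of $\Delta$ close to the identity preserves two given lifts and their common perpendicular, so it is trivial. Hence $\Delta$ is discrete, and $\Gamma$ has finite index in it.

Consider all isometries $F$ from $\tilde S$ to the universal cover of $S$ or $S'$ that carry $\LL$ onto the lifts of a dominant geodesic. Pulling back the deck group by $F$ gives a subgroup $G\subset\Delta$ of finite index. There are finitely many such groups, and $\Delta$ permutes them by conjugation. Let $G_0$ be their intersection. Each $G$ gives a cost $\kappa_G$ and a variance $Q_G$ on combinations of arcs of $\LL$. Both depend only on the $G$-orbits of the arcs.

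Lift to $\tilde S/G_0$ the measure of maximal entropy associated with $G$, and normalize it. On each component of the complement of $\LL/G_0$ the result is the measure of maximal entropy, with weight proportional to the area. This description does not involve $G$. Therefore the costs are $\Delta$-invariant, and
\[
\kappa_G=r_G\,\kappa_\Gamma,\qquad r_G=[\Delta:\Gamma]/[\Delta:G].
\]
Since $a$ has a cheap letter, $r_G\ge1$. Let $\mathcal S$ and $\mathcal S'$ be the sets of groups with $r_G=1$ that come from $S$ and from $S'$ respectively. Then $\Gamma\in\mathcal S$. For all these groups the cost is the same, and we call it $\kappa$.

\begin{claim}\label{variance}
Let $G$ belong to one of $\mathcal S,\mathcal S'$. Let $w$ be a word containing the word $u$ of Theorem \ref{isometry}, and let $W$ be a padding of $w$ for the surface $\tilde S/G$. Then there are $G'$ in the other set and cheap letters $p,p'$ such that
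\[
Q_{G'}(W_1+p+p')\ge Q_G(W).
\]
\end{claim}
\begin{proof}
Apply Theorem \ref{matching} to $\tilde S/G$. The word that matches $W_i$ contains a word that matches $u$. By Theorem \ref{isometry} and \eqref{unique} it equals $F(W_i)$, for an isometry $F$ as above. Let $G'$ be the group given by $F$. The list $\cc$ has at least $4i-2$ further letters. So
\[
r_{G'}\kappa(W_i)+(4i-2)\kappa_0\le\kappa_{G'}(\cc)\le\kappa(W)=\kappa(W_i)+(4i-2)\kappa_0 .
\]
Hence $r_{G'}=1$ and $\cc$ has exactly $|W|$ letters. We may therefore take $i=1$. The same inequalities then show that $\cc$ consists of $F(W_1)$ and two cheap letters, and that it has the same cost as $W$.

There are finitely many such configurations, so one of them occurs for a sequence $q\to0$. The inequality $\Pi_\cc(q)\ge\Pi_W(q)$ and the expansion \eqref{taylor} now give the claim.
\end{proof}

In particular $\mathcal S'$ is not empty. Let $e_0$ be an arc of cost $\kappa_0$. By Lemma \ref{asymmetric} there is an arc $e$ with trivial stabilizer in $\Delta$. Let $e_1,\dots,e_m$ represent the $G_0$-orbits in $\Delta e$. We view each $Q_G$ as a quadratic form on $\R^{m+1}$, through $z\mapsto\sum z_je_j$. Consider the open cone given by
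\[
z_1,\dots,z_m>0,\qquad z_0\kappa_0>4\sum_{j\ge1}z_j\kappa(e_j).
\]

Let $z$ be an integer point of this cone and let $N$ be large and even. Form a word $w_N$ that starts at one of the lifts of $e_0$, runs through $u$, passes $2Nz_j$ times back and forth between the two lifts of $e_j$ for each $j\ge1$, and returns to its starting lift. Use connecting letters that do not depend on $N$. Pad $w_N$ by going back and forth across $e_0$, with $K=Nz_0/2$. The inequality defining the cone ensures that $K>\kappa(w_N)/\kappa_0$.

The arcs of the padded word add up to $2N\sum z_je_j$, apart from a bounded combination of finitely many fixed arcs. Divide the inequality of Claim \ref{variance} by $4N^2$ and let $N\to\infty$. Doing this in both directions, we get
\[
\max_{G\in\mathcal S}Q_G(z)=\max_{G'\in\mathcal S'}Q_{G'}(z).
\]
By homogeneity and continuity this holds on the whole cone. There are finitely many forms, so some $G\in\mathcal S$ and $G'\in\mathcal S'$ satisfy $Q_G=Q_{G'}$ on an open set, and hence on all of $\R^{m+1}$.

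Let $g\in G$. The arcs $e$ and $ge$ lie in the same $G$-orbit, so $Q_G(e-ge)=0$. Hence $Q_{G'}(e-ge)=0$. The two arcs have the same cost, so Lemma \ref{arcs} gives $ge=g'e$ for some $g'\in G'$. Since $e$ has trivial stabilizer, $g=g'$. Thus $G\subset G'$, and by symmetry $G=G'$. Therefore $S$ and $S'$ are both isometric to $\tilde S/G$. This proves Theorem \ref{growth} and the Main Theorem. \qed

\section{Appendix}
Here we prove the two facts about arcs that were used in \S6.

\subsection{The variance distinguishes arcs}
\begin{lem}\label{arcs}
In the setting of \S\ref{complement}, let $e,e^*$ be arcs with $\kappa(e)=\kappa(e^*)$ and $Q(e-e^*)=0$. Then $e^*\in\Gamma e$.
\end{lem}
\begin{proof}
The hypotheses say that $\varphi_e-\varphi_{e^*}$ is the flow derivative of a continuous function on $\Omega_a$. Let $e=\{\alpha,\beta\}$, and let $R$ be its region. Consider the four geodesics from $\alpha^\pm$ to $\beta^\pm$, each weighted by the product of the two signs. Truncate them at horocycles about their ends. Each end is shared by two geodesics of opposite weights. So the weighted sum of the integrals of $\varphi_e-\varphi_{e^*}$ tends to $0$ as the horocycles shrink.

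An arc in $R$ divides the limit set of $R$ into two parts. Let $\chi$ be the indicator function of one of them. The geodesic from $x$ to $y$ crosses the arc $\chi(x)+\chi(y)-2\chi(x)\chi(y)$ times. So the arc contributes
\[
-2\big(\chi(\alpha^+)-\chi(\alpha^-)\big)\big(\chi(\beta^+)-\chi(\beta^-)\big)
\]
to the weighted count of crossings. This is $\pm2$ if the arc is $e$, and $0$ otherwise. The errors from truncation cancel in the limit, because geodesics with a common end are asymptotic. Hence the weighted sum tends to $\pm2$ unless $e$ lies in the orbit of $e^*$.
\end{proof}

\subsection{Arcs without symmetry}
\begin{lem}\label{asymmetric}
Some arc has trivial stabilizer in $\Delta$.
\end{lem}
\begin{proof}
Fix a region $R$ and a boundary line $\alpha$ of $R$. The stabilizer $\Delta_R$ acts cocompactly on $R$, with critical exponent $h_*$. Modulo the translations along $\alpha$, the number of arcs in $R$ that start on $\alpha$ and have length at most $T$ therefore grows at the exponential rate $h_*$.

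A non-trivial isometry that preserves such an arc either is the reflection in it, or is an involution that exchanges its ends and fixes its midpoint. Mirrors are locally finite, so the first case accounts for finitely many arcs modulo translations. In the second case the arc is determined by the involution. After a translation along $\alpha$, this involution fixes a point of $R$ within $T/2+O(1)$ of a base point. Only finitely many elements of $\Delta_R$ fix a point of a given compact set. So the number of these involutions grows at a rate of at most $h_*/2$, and most arcs have trivial stabilizer.
\end{proof}

\end{document}
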